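\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Hb}{\mathcal{H}_{\mathrm{b}}}
\newcommand{\Ff}{\mathcal{F}_{\mathrm{fin}}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle #1|#2\rangle}
\newcommand{\vac}{|0\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{\bf Definition}
\newtheorem{remark}[theorem]{\bf Remark}

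\begin{document}

\title[Dispersive many-body systems]{On the asymptotic completeness of dispersive many-body systems in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A particle with an arbitrary continuous kinetic energy, divergent at infinity, is coupled in a translation invariant way to massive relativistic bosons in $\R^d$. Let $d\ge 2n+3$. If the coupling creates and annihilates bosons (the massive Nelson model), we prove asymptotic completeness below the $(n+1)$-boson threshold. If it is a pair potential between the particle and each of $n$ bosons, we prove asymptotic completeness at all energies. In the same energy ranges, and for almost every total momentum, there is no singular continuous spectrum and the eigenvalues do not accumulate. The coupling may have any strength, and nothing is assumed about the bound states or thresholds of the subsystems. The proof replaces positive commutators by a Hilbert--Schmidt estimate averaged over the total momentum.
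\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
When the kinetic energy of a many-body system is a quadratic form, a bound cluster moves like a free particle whose mass is known in advance. The proofs of asymptotic completeness by positive commutators \cite{SiS,Gra} rest on this fact. So does the Mourre estimate obtained by Damak and Georgescu \cite{DaG} for systems in which particles are created and annihilated, and these authors single out non-quadratic kinetic energies as a major obstacle.

For such \emph{dispersive} systems the energy of a cluster is an unknown function of its momentum. It need not be convex, several such functions may cross, and those which come from embedded eigenvalues are not known to be smooth. Mourre estimates exist under special hypotheses \cite{Der,Ger}, and completeness is known for charge transfer models \cite{Zie} and for certain three-body systems \cite{BrS}. The general problem is described as open in \cite{DyM,Kru}.

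The basic example with creation and annihilation is the Nelson model with massive bosons. For a confined particle, completeness was proved by Derezi\'nski and G\'erard \cite{DeG}. For translation invariant models it was obtained in \cite{FGS} under restrictions on the coupling and the energy, and in \cite{GMR} with a cutoff which allows at most one boson. The work closest to ours is that of Dybalski and M{\o}ller \cite{DyM}. Using the Mourre estimate of \cite{MR}, they prove completeness at arbitrary coupling below the two-boson threshold, where only one boson can leave the particle. We know of no published result at arbitrary coupling above this threshold.

\subsection{}
Here we treat any number $n$ of escaping bosons at arbitrary coupling, provided that the space dimension satisfies $d\ge2n+3$. Theorem \ref{th:nelson} concerns the Nelson model below the $(n+1)$-boson threshold. Theorem \ref{th:nbody} concerns an $(n+1)$-body system with recoil and relativistic kinetic energies, at all energies. Neither theorem requires rotation invariance, any smoothness of the kinetic energy of the particle, or any spectral hypothesis.

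The results fall short of the physical problem. They say nothing about $d=3$. For the Nelson model in a fixed dimension they cover only finitely many thresholds. Moreover, the bosons interact with each other only through the particle.

\subsection{}
As in \cite{DeG}, one has to show that a state which radiates no boson is a bound state. In such a state a boson present at a late time was emitted in the past and will be absorbed in the future. We pair these two descriptions. This is the double Duhamel argument, by which Tao \cite{Tao} obtained compactness of the non-radiative part of solutions of nonlinear Schr\"odinger equations in dimension $d\ge5$.

The argument needs the amplitude for emission and reabsorption after a time $\tau$ to decay in $\tau$. Dispersion of the boson does not give this directly, because the recoiling system may follow the boson. Two observations overcome the difficulty. First, the amplitude is a convolution in the total momentum. By Plancherel's theorem it is $O(\tau^{-d/2})$ in quadratic mean, whatever the recoiling system does, as soon as the operator which describes that system is Hilbert--Schmidt. Second, this operator is Hilbert--Schmidt, with norm $O(\tau^{n-1})$, if we follow the \emph{oldest} of the $n$ bosons. The second point is akin to the compactness of connected kernels in the Weinberg--van Winter equation \cite[\S XIII.5]{RS}.

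Section \ref{s:main} contains the framework and the statements. Section \ref{s:vac} introduces the emission amplitudes and the asymptotic vacua. In Section \ref{s:det} we show that states below the $(n+1)$-boson threshold are detected by removing at most $n$ bosons. The main estimate is proved in Section \ref{s:comp} and the theorems are deduced in Section \ref{s:proof}. An Appendix recalls the construction of the wave operator.

\subsection{Notations}
Let $X=\R^d$ with $d\ge3$, $\cD=C_c^\infty(X)$ and $\jap{t}=(1+t^2)^{1/2}$. Scalar products are antilinear in the first argument. $L(\cG)$ is the space of bounded operators on a Hilbert space $\cG$ and $S_2(\cG)$ is the space of Hilbert--Schmidt operators. The Hilbert--Schmidt norm is denoted $\|\cdot\|_2$.

The one-boson space is $\fh=L^2(X)$, with momentum variable $k$ and position operator $y=i\nabla_k$. Let $\cF$ be the symmetric Fock space over $\fh$, with vacuum $\vac$ and number operator $N$, and let $\Ff$ be the space of vectors with finitely many bosons. We set
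\[
a(h)=\int\bar h(k)a(k)\rd k,\qquad \phi(h)=a(h)+a^*(h),\qquad U(h)=\e^{i\phi(h)}.
\]
The symbols $\Gamma$ and $\dG$ denote second quantization, and $\Sym$ is the orthogonal projection onto functions symmetric in the boson variables.

\section{Framework and main results}\label{s:main}

\subsection{The Hamiltonian}
We fix the following data.
\begin{itemize}
\item[(a)] A continuous function $\Omega:X\to[0,\infty[$ which tends to infinity at infinity.
\item[(b)] A function $v\in L^2(X)\cap C^\infty(X)$ and a real Schwartz function $V$ on $X$. We assume that $V=0$ or $v=0$.
\item[(c)] A number $m>0$. We set $\omega(k)=\sqrt{k^2+m^2}+\sup|V|$.
\end{itemize}
The constant $\sup|V|$ is present only when the number of bosons is conserved, and then it merely shifts the energy in each sector.

Let $x,p$ be the position and momentum of the particle, and let $v_x(k)=\e^{-ikx}v(k)$ and $V_x=V(y-x)$. On $\cH=L^2(X)\otimes\cF$ we consider
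\begin{equation}\label{eq:H}
H=H^0+I_x,\qquad H^0=\Omega(p)+\dG(\omega),\qquad I_x=\phi(v_x)+\dG(V_x).
\end{equation}
This operator commutes with the total momentum $P=p+\dG(k)$. We apply $\e^{ix\cdot\dG(k)}$ and then a Fourier transformation in $x$. This identifies $\cH$ with $L^2(X,\rd P;\cF)$ and $H$ with the direct integral of the operators
\begin{equation}\label{eq:HP}
H(P)=H^0(P)+I,\qquad H^0(P)=\Omega(P-\dG(k))+\dG(\omega),\qquad I=\phi(v)+\dG(V(y)).
\end{equation}
They are self-adjoint on $D(H^0(P))$, they have a common lower bound $E_0$, and
\begin{equation}\label{eq:apriori}
\|Nu\|+\|\dG(\omega)u\|+\|Iu\|\le C\|(H(P)+i)u\|
\end{equation}
with $C$ independent of $P$. If $V=0$ this follows from the Kato--Rellich theorem. If $v=0$ it holds because $H(P)$ commutes with $N$ and $H(P)\ge mN$.

We write $\psi_t=\e^{-itH}\psi$ for $\psi\in\cH$ and $h_t=\e^{-it\omega}h$ for $h\in\fh$.

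\subsection{The wave operator}
The space of \emph{bound states}, or dressed particles, is
\[
\Hb=\{\psi\in\cH\mid \psi(P)\text{ belongs to the pure point subspace of }H(P)\text{ for a.e. }P\}.
\]
Embedded eigenvalues are included. The next fact is standard; it follows from Lemma \ref{lm:ac} and Proposition \ref{pr:fock} below.

\begin{proposition}\label{pr:wave}
For $h\in\cD$ the strong limit $U^+(h)=\lim_{t\to+\infty}\e^{itH}U(h_t)\e^{-itH}$ exists. There is a unique isometry $W^+:\Hb\otimes\cF\to\cH$ such that $W^+(\psi\otimes U(h)\vac)=U^+(h)\psi$.
\end{proposition}

The range of $W^+$ consists of the states which become, for large times, a dressed particle accompanied by free bosons. We consider only $t\to+\infty$, the case $t\to-\infty$ being identical.

\subsection{Creation-annihilation interactions}
Let $\Sigma_0(P)$ be the bottom of the spectrum of $H(P)$. The \emph{$j$-boson thresholds} are defined by
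\begin{equation}\label{eq:thr}
\Sigma_{j+1}(P)=\inf_{k\in X}\big(\Sigma_j(P-k)+\omega(k)\big).
\end{equation}
In particular $\Sigma_j\ge E_0+jm$.

\begin{theorem}\label{th:nelson}
Let $V=0$, $n\ge1$ and $d\ge2n+3$.
\begin{itemize}
\item[(i)] The spectral subspace of $(P,H)$ associated to the set $\{(P,E)\mid E<\Sigma_{n+1}(P)\}$ is contained in the range of $W^+$.
\item[(ii)] For almost every $P$, the operator $H(P)$ has no singular continuous spectrum below $\Sigma_{n+1}(P)$, and for each $E<\Sigma_{n+1}(P)$ it has only finitely many eigenvalues $\le E$, counted with multiplicity.
\end{itemize}
\end{theorem}

\subsection{Conserved number of particles}
Let $v=0$. Up to an additive constant, the restriction of $H$ to the $n$-boson sector $\cH^{(n)}=L^2(X)\otimes L^2_{\mathrm{sym}}(X^n)$ is the $(n+1)$-body Hamiltonian
\[
H^{(n)}=\Omega(p)+T_n+\sum_{j=1}^nV(y_j-x),\qquad T_n=\sum_{j=1}^n\sqrt{k_j^2+m^2}.
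\]
We set $\Hb^{(n)}=\Hb\cap\cH^{(n)}$. Note that $\Hb^{(0)}=L^2(X)$.

\begin{theorem}\label{th:nbody}
Let $v=0$, $n\ge1$ and $d\ge2n+3$.
\begin{itemize}
\item[(i)] For $0\le r\le n$ the channel wave operator
\[
W_r^+=\lim_{t\to+\infty}\e^{itH^{(n)}}\Sym\big(\e^{-itH^{(n-r)}}\otimes\e^{-itT_r}\big)
\]
exists as a strong limit on $\Hb^{(n-r)}\otimes L^2_{\mathrm{sym}}(X^r)$. The space $\cH^{(n)}$ is the orthogonal direct sum of the ranges of $W_0^+,\dots,W_n^+$.
\item[(ii)] For almost every $P$, the fiber $H^{(n)}(P)$ has no singular continuous spectrum, and it has only finitely many eigenvalues in each bounded set, counted with multiplicity.
\end{itemize}
\end{theorem}

\section{Emission amplitudes and asymptotic vacua}\label{s:vac}

\subsection{The pull-through formula}
Let $\overline{V_k(k')}$ be the integral kernel of $V(y)$. The $V_k$ are translates of a Schwartz function, so $k\mapsto V_k\in\fh$ is smooth. We set $S(k)=v(k)+a(V_k)$. Then
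\begin{equation}\label{eq:comm}
a(k)\e^{-itH^0(q)}=\e^{-it(H^0(q-k)+\omega(k))}a(k),\qquad [a(k),I]=S(k),\qquad [a(k),S(k')]=0.
\end{equation}
The amplitude for the successive emission of bosons $k_1,\dots,k_r$ is defined by $C_0(t,q)=\e^{-itH(q)}$ and
\begin{multline}\label{eq:C}
C_r(t,q;k_1,\dots,k_r)\\
=-i\int_0^t\e^{-i\sigma\omega(k_1)}C_{r-1}(\sigma,q-k_1;k_2,\dots,k_r)\,S(k_1)\,\e^{-i(t-\sigma)H(q)}\rd\sigma.
\end{multline}
Thus $k_1$ is the oldest boson and $\sigma$ is its age at time $t$.

\begin{lemma}\label{lm:pull}
For $u\in\Ff$ we have, in $L^2(X^j;\cF)$,
\begin{multline}\label{eq:pull}
a(k_1)\cdots a(k_j)\e^{-itH(P)}u=\Sym\sum_{l=0}^j\frac{j!}{l!}\,\e^{-it(\omega(k_1)+\dots+\omega(k_l))}\\
\times C_{j-l}(t,P-k_1-\dots-k_l;k_{l+1},\dots,k_j)\,a(k_1)\cdots a(k_l)u.
\end{multline}
\end{lemma}

\begin{proof}
Expand $\e^{-itH(P)}u$ in a Dyson series in $I$. The series converges in the graph norm of every power of $N$. Indeed, $H^0(P)$ commutes with $N$. If $V=0$, the term of order $r$ has norm $O(C^r/\sqrt{r!})$ and contains at most $r$ more bosons than $u$. If $v=0$, then $I$ preserves $N$ and is bounded on each sector.

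We may therefore move the annihilation operators to the right, term by term, by \eqref{eq:comm}. Each $a(k_i)$ either reaches $u$ or turns one factor $I$ into $S(k_i)$. There are $j!/l!$ ways to choose the $l$ operators which reach $u$ and the order in time of the others. Resumming the Dyson series between consecutive factors $S(k_i)$ gives \eqref{eq:pull}.
\end{proof}

For $j=1$ we use a shorter notation. Define operators $A$ and $S$ from $\cF$ to $L^2(X;\cF)=\fh\otimes\cF$ by $(Au)(k)=a(k)u$ and $(Su)(k)=S(k)u$. Then
\[
\|Au\|^2=\ip{u}{Nu},\qquad Su=v\otimes u+(V(y)\otimes1)Au.
\]
Let $H_1(P)$ be the operator of multiplication by $H(P-k)+\omega(k)$ on $L^2(X;\cF)$. By \eqref{eq:apriori}, and since $\Ff\cap D(H(P))$ is a core for $H(P)$, we get
\begin{equation}\label{eq:duh}
\e^{itH_1(P)}A\e^{-itH(P)}u=Au-i\int_0^t\e^{isH_1(P)}S\e^{-isH(P)}u\,\rd s,\qquad u\in D(H(P)).
\end{equation}

\subsection{Asymptotic vacua}
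The Hessian of $\omega$ is everywhere non-degenerate. Hence the method of stationary phase gives
\begin{equation}\label{eq:disp}
\sup_{x\in X}\Big|\int\e^{ikx-it\omega(k)}g(k)\rd k\Big|\le C_g\jap{t}^{-d/2},\qquad g\in\cD.
\end{equation}
Since $v$ is smooth and $V\in L^2(X)$, it follows that
\begin{equation}\label{eq:disp2}
\sup_x\big(|\ip{h_t}{v_x}|+\|V_xh_t\|\big)\le C_h\jap{t}^{-d/2},\qquad h\in\cD.
\end{equation}

On $\fh\otimes\cH$ let $H_1=\omega\otimes1+1\otimes H$ and $P_1=k\otimes1+1\otimes P$. The fibers of $H_1$ with respect to $P_1$ are the operators $H_1(P)$. Acting in each fiber, $A$ and $S$ define operators from $D(H)$ to $\fh\otimes\cH$.

For $\psi\in D(H)$ the vector $\e^{itH_1}A\psi_t$ is bounded in $t$. Its partial scalar product with $h\in\cD$ is $a_t(h)\psi$, where $a_t(h)=\e^{itH}a(h_t)\e^{-itH}$ in the representation \eqref{eq:H}. By \eqref{eq:duh},
\[
\frac{\rd}{\rd t}a_t(h)\psi=-i\e^{itH}\big(\ip{h_t}{v_x}+a(V_xh_t)\big)\psi_t,
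\]
which is integrable by \eqref{eq:disp2}. So $a_t(h)\psi$ has a norm limit $a^+(h)\psi$ as $t\to+\infty$, and $\e^{itH_1}A\psi_t$ has a weak limit $A^+\psi$. The operator $J=A^+(H+i)^{-1}$ is bounded and intertwines the unitary groups generated by $(P,H)$ and $(P_1,H_1)$.

\begin{definition}
The space of \emph{asymptotic vacua} is $\cK=\ker J$.
\end{definition}

This space reduces $P$ and $H$, and also $N$ if $v=0$. Thus $\cK=\int^\oplus\cK(P)\rd P$, and $\cK(P)$ reduces $H(P)$ for almost every $P$. If $\psi\in\cK\cap D(H)$ then $A^+\psi_t=0$ for all $t$, so \eqref{eq:duh} gives
\begin{equation}\label{eq:future}
A\psi_t=i\int_0^\infty\e^{isH_1}S\psi_{t+s}\,\rd s,
\end{equation}
where the improper integral converges weakly.

\begin{lemma}\label{lm:ac}
For almost every $P$ the restriction of $H(P)$ to $\cK(P)^\perp$ is absolutely continuous. In particular $\Hb\subset\cK$.
\end{lemma}

\begin{proof}
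Let $h\in\cD$ and let $\psi\in\cH$ be a bounded function of $P$. The Fourier transform of the joint spectral measure of $(P_1,H_1)$ in the vector $h\otimes\psi$ is
\[
(x,t)\mapsto\int\e^{ikx-it\omega(k)}|h(k)|^2\rd k\cdot\int\e^{iqx}\ip{\psi(q)}{\e^{-itH(q)}\psi(q)}\rd q.
\]
The second factor is bounded in $L^2(\rd x)$ uniformly in $t$. By \eqref{eq:disp} the product belongs to $L^2(\R^{d+1})$, so the measure is absolutely continuous. Such vectors are total. Hence $1_Z(P_1,H_1)=0$ for each null set $Z\subset\R^{d+1}$, and therefore $1_Z(P,H)J^*=0$.

Thus for each $\psi\in\cK^\perp$ the measure $\rd P\,\rd\mu_P(E)$ is absolutely continuous, where $\mu_P$ is the spectral measure of $H(P)$ in $\psi(P)$. By uniqueness of disintegration, almost every $\mu_P$ is absolutely continuous. It remains to apply this to countably many $\psi$ whose values are total in almost every $\cK(P)^\perp$.
\end{proof}

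\section{Detectors}\label{s:det}

\begin{definition}\label{df:det}
A \emph{detector of order} $j\ge0$ is an operator $M:\cF\to L^2(X^j)$ of the form
\[
(Mu)(k_1,\dots,k_j)=\zeta(k_1)\cdots\zeta(k_j)\,\ip{e}{a(k_1)\cdots a(k_j)u}
\]
with $e\in\Ff$ and $\zeta\in\cD$, $0\le\zeta\le1$. For $j=0$ this is the functional $u\mapsto\ip{e}{u}$.
\end{definition}

A detector removes $j$ bosons, wherever they are in space, and tests whether what remains is in the state $e$. It is bounded because $e\in\Ff$. The next proposition is a variant of the HVZ theorem, and its proof uses the localization technique of \cite{DeG,Mol}.

\begin{proposition}\label{pr:det}
Let $n\ge0$, $E\in\R$ and $\varepsilon>0$. There are finitely many detectors $M_\alpha$ of order $\le n$ such that
\begin{equation}\label{eq:det}
\|u\|^2\le\sum_\alpha\|M_\alpha u\|^2
\end{equation}
whenever $\Sigma_{n+1}(q)\ge E+\varepsilon$ and $u=1_{]-\infty,E]}(H(q))u$.
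\end{proposition}

\begin{proof}
We argue by induction on $n$. For $n=-1$ the statement holds with no detectors, because $u=0$. Let $n\ge0$ and $\|u\|=1$. All estimates below are uniform in $q$ and $u$.

(i) Fix $c>|E_0|$ and set $R_q=(H(q)+c)^{-1}$ and $R^0_q=(H^0(q)+c)^{-1}$. The functions $(\Omega+\lambda)^{-1}$ with $\lambda\ge c$ are uniformly equicontinuous, so $q\mapsto R^0_q$ is uniformly norm continuous. The same holds for $R_q$, by \eqref{eq:apriori} and the identity
\[
R_q-R_{q'}=(1-IR_q)^*(R^0_q-R^0_{q'})(1-IR_{q'}).
\]
Since $\omega\to\infty$ at infinity, it follows that $k\mapsto(H(q-k)+\omega(k)-z)^{-1}$ is uniformly norm continuous for each $z\notin\R$.

Let $\chi=1-\e^{-|y|^2/\rho^2}$, acting on the first factor of $\fh\otimes\cF$. The operator $1-\chi$ is the convolution in $k$ with a probability measure which concentrates at zero as $\rho\to\infty$. Moreover $\|\chi v\|\to0$ and $\sup|\chi V|\to0$. Therefore
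\begin{equation}\label{eq:chi}
\|[\chi,(H_1(q)-z)^{-1}]\|\to0,\qquad\|\chi S(H(q)-z)^{-1}\|\to0\qquad\text{as }\rho\to\infty.
\end{equation}

(ii) Choose $\theta\in C_c^\infty(\R)$ equal to $1$ on $[E_0,E]$ and to $0$ above $E+\varepsilon/3$. By the Helffer--Sj\"ostrand formula, $\theta(\lambda)=\int(\lambda-z)^{-1}\rd\mu(z)$ for a compactly supported measure such that $\int|\mathrm{Im}\,z|^{-2}\rd|\mu|<\infty$. The Laplace transform of \eqref{eq:duh} is
\[
A(H(q)-z)^{-1}u=(H_1(q)-z)^{-1}Au-(H_1(q)-z)^{-1}S(H(q)-z)^{-1}u.
\]
We multiply by $\chi$, integrate against $\mu$, and use \eqref{eq:chi} and dominated convergence. Since $\theta(H(q))u=u$, the vector $w=\chi Au$ satisfies
\begin{equation}\label{eq:w}
\|w-\theta(H_1(q))w\|\to0\qquad\text{as }\rho\to\infty.
\end{equation}

(iii) For $k\in X$ let $E'$ be the least integer multiple of $\varepsilon/3$ which is $\ge E+\varepsilon/3-\omega(k)$. The value of $\theta(H_1(q))w$ at $k$ has energy $\le E'$ for $H(q-k)$, and \eqref{eq:thr} gives $\Sigma_n(q-k)\ge E'+\varepsilon/3$. Only finitely many values $E'\ge E_0$ occur. So the induction hypothesis provides a finite column $\mathbf M$ of detectors of order $\le n-1$, independent of $\rho$ and acting on the factor $\cF$, such that
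\[
\|\theta(H_1(q))w\|\le\|\mathbf M\theta(H_1(q))w\|.
\]
Since $\mathbf M$ commutes with $\chi$, we obtain from \eqref{eq:w} that $\|w\|\le\|\mathbf MAu\|+o(1)$.

Now $\|\omega^{1/2}Au\|$ is bounded by \eqref{eq:apriori}. Hence we can fix $\rho$, and a function $\zeta\in\cD$ with $0\le\zeta\le1$ which equals $1$ on the supports of the cutoffs occurring in $\mathbf M$, such that
\begin{equation}\label{eq:far}
\|w\|\le\|\zeta\mathbf MAu\|+\tfrac14.
\end{equation}
Each component of $\zeta\mathbf MAu$ is bounded in modulus by $|Mu|$, where $M$ is a detector of order $\le n$ with cutoff $\zeta$.

(iv) Let $\kappa=1-\chi^2$. This is a function of $y$ with values in $[0,1]$ which vanishes at infinity. From $1-\Gamma(\kappa)\le\dG(1-\kappa)$ we get
\[
1\le\ip{u}{\Gamma(\kappa)u}+\|w\|^2.
\]
The operator $\Gamma(\kappa)(\dG(\omega)+1)^{-1}$ is compact, since it is compact on each sector and its norm on the $r$-th sector tends to zero. By \eqref{eq:apriori} the vectors $\Gamma(\kappa)u$ lie in a fixed compact set. So there is an orthogonal projection $F$ onto a finite dimensional subspace of $\Ff$ such that
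\[
\ip{u}{\Gamma(\kappa)u}\le\|Fu\|+\tfrac18\le\|Fu\|^2+\tfrac38.
\]
Together with \eqref{eq:far} this gives $\frac12\le\|Fu\|^2+2\|\zeta\mathbf MAu\|^2$. The term $\|Fu\|^2$ is a finite sum of squares of detectors of order zero. Absorbing the constants in the vectors $e$, we obtain \eqref{eq:det}.
\end{proof}

\section{Compactness of the space of vacua}\label{s:comp}

In this section we fix $n$ such that $d\ge2n+3$. We set $\cG=\cF$ if $V=0$, and $\cG=1_{[0,n]}(N)\cF$ if $V\neq0$. The space $\cG$ is stable under $\e^{-itH(q)}$ and under the annihilation operators, and $k\mapsto S(k)$ is a smooth function with values in $L(\cG)$. Operators on $\cF$ are restricted to $\cG$, and adjoints are taken after this restriction.

\subsection{Averaging over the total momentum}

\begin{lemma}\label{lm:loop}
Let $g\in\cD$, let $F,G:X\to L(\cG)$ be smooth in norm, and let $Q\subset X$ be a bounded Borel set. There is a constant $C$ such that, for each $\tau\in\R$ and each bounded measurable $B:X\to S_2(\cG)$, the function
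\[
\Lambda(P)=\int g(k)\e^{-i\tau\omega(k)}F(k)B(P-k)G(k)\rd k
\]
satisfies $\|\Lambda\|_{L^2(Q;S_2)}\le C\jap{\tau}^{-d/2}\sup_q\|B(q)\|_2$.
\end{lemma}

\begin{proof}
We may set $B=0$ outside a fixed ball containing $Q-\operatorname{supp}g$. Then $\|B\|_{L^2(X;S_2)}\le C\sup\|B\|_2$. If $F=G=1$, then $\Lambda$ is the convolution of $B$ with the scalar function $g\e^{-i\tau\omega}$. The estimate follows from \eqref{eq:disp} and from Plancherel's theorem for functions with values in the Hilbert space $S_2(\cG)$.

The constant does not change if $g$ is multiplied by $\e^{ikx}$. On the support of $g$ we can write $F(k)=\int\e^{ikx}\tilde F(x)\rd x$ with $\int\|\tilde F(x)\|\rd x<\infty$, and similarly for $G$. Integration over these two representations gives the general case.
\end{proof}

\subsection{The double Duhamel argument}
We say that $\psi'\in L^2(X;\cG)$ is \emph{simple} if it is a finite sum of functions $P\mapsto b(P)u$, where $b$ is bounded and measurable with bounded support and $u\in\cG$ has the form $a^*(h_1)\cdots a^*(h_r)\vac$ with $h_i\in\cD$.

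The operator $M^*M$ associated to a detector of positive order is in general not compact. The next proposition shows that it acts like a Hilbert--Schmidt operator on a vacuum at large times.

\begin{proposition}\label{pr:key}
Let $M$ be a detector of order $j\le n$. There is $K\in L^2_{\mathrm{loc}}(X;S_2(\cG))$ such that
\begin{equation}\label{eq:key}
\lim_{t\to+\infty}\big(\ip{M\psi_t}{M\psi'_t}-\ip{\psi_t}{K\psi'_t}\big)=0
\end{equation}
for each $\cG$-valued $\psi\in\cK\cap D(H)$ and each simple $\psi'$. Here $M$ and $K$ act in each fiber.
\end{proposition}

\begin{proof}
Note that $K\psi'_t\in\cH$, because $\|\psi'_t(P)\|$ is bounded and has bounded support. If $j=0$ we take $K=M^*M$. Let $j\ge1$, and let $M'$ be the detector of order $j-1$ with the same $e$ and $\zeta$. Writing $k=k_1$, we have
\[
(Mu)(k,\cdot)=\zeta(k)M'(Au)(k).
\]
Let $Q$ be a ball which contains the support of $\psi'$.

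(i) \emph{Expansion in the future.} Let $\sigma\ge0$, let $G:X\to L(\cG)$ be smooth, and let $\eta:X\to\cG$ be bounded and supported in $Q$. Let $Y(q):\cG\to L^2(X^{j-1})$ be a measurable family of operators with bounded Hilbert--Schmidt norms. Consider the function
\begin{equation}\label{eq:f}
f(P;k,\cdot)=\zeta(k)\e^{-i\sigma\omega(k)}Y(P-k)G(k)\eta(P).
\end{equation}
We have $\ip{M\psi_t}{f}=\ip{A\psi_t}{\zeta M'^*f}$. Inserting \eqref{eq:future}, we find
\begin{equation}\label{eq:pair}
\ip{M\psi_t}{f}=-i\int_0^\infty\ip{\psi_{t+s}}{\Lambda_{s,\sigma}\eta}\,\rd s,
\end{equation}
where
\[
\Lambda_{s,\sigma}(P)=\int\zeta(k)^2\e^{-i(s+\sigma)\omega(k)}S(k)^*\,\e^{-isH(P-k)}M'^*Y(P-k)\,G(k)\,\rd k.
\]
We apply Lemma \ref{lm:loop} with $B(q)=\e^{-isH(q)}M'^*Y(q)$. This gives
\begin{equation}\label{eq:Lambda}
\|\Lambda_{s,\sigma}\|_{L^2(Q;S_2)}\le C\jap{s+\sigma}^{-d/2}\sup_q\|Y(q)\|_2
\end{equation}
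with $C$ independent of $s$, $\sigma$ and $Y$.

(ii) \emph{Expansion in the past.} We expand $M\psi'_t$ by Lemma \ref{lm:pull}. Since $M\psi_t$ is symmetric in $k_1,\dots,k_j$, the projection $\Sym$ may be omitted in the scalar product. We shall use two facts. First, \eqref{eq:C} implies
\begin{equation}\label{eq:Cbound}
\|C_r(\sigma,q;k_1,\dots,k_r)\|_{L(\cG)}\le C\sigma^r\qquad\text{if }k_1,\dots,k_r\in\operatorname{supp}\zeta,
\end{equation}
uniformly in $q$. Second, an operator $u\mapsto\ip{\xi(\cdot)}{u}$ from $\cG$ to $L^2(X^{j-1})$ has Hilbert--Schmidt norm $\|\xi\|_{L^2(X^{j-1};\cG)}$.

(iii) \emph{The terms with $l\ge1$.} Since $\psi'$ is simple, $a(k_1)\cdots a(k_l)\psi'(P)$ is a finite sum of products $h_1(k_1)\cdots h_l(k_l)\eta(P)$ with $h_i\in\cD$ and $\eta$ as in (i). Each product contributes a constant multiple of a function \eqref{eq:f}, with $\sigma=t$, $G=h_1$ and
\begin{multline*}
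(Y(q)u)(k_2,\dots,k_j)=\prod_{i=2}^j\zeta(k_i)\prod_{i=2}^l\e^{-it\omega(k_i)}h_i(k_i)\\
\times\ip{e}{C_{j-l}(t,q-k_2-\dots-k_l;k_{l+1},\dots,k_j)u}.
\end{multline*}
By (ii) we have $\|Y(q)\|_2\le C\jap{t}^{j-1}$. By \eqref{eq:pair} and \eqref{eq:Lambda} the contribution to $\ip{M\psi_t}{M\psi'_t}$ is at most
\[
C\jap{t}^{j-1}\int_0^\infty\jap{s+t}^{-d/2}\rd s\le C'\jap{t}^{j-d/2},
\]
and this tends to zero.

(iv) \emph{The term with $l=0$.} By \eqref{eq:C}, this term is $-i\,j!$ times the integral over $\sigma\in[0,t]$ of the functions \eqref{eq:f} with $G(k)=S(k)$, $\eta=\psi'_{t-\sigma}$ and
\[
(Y(q)u)(k_2,\dots,k_j)=\zeta(k_2)\cdots\zeta(k_j)\,\ip{e}{C_{j-1}(\sigma,q;k_2,\dots,k_j)u}.
\]
Here $\|Y(q)\|_2\le C\sigma^{j-1}$. The corresponding operators $\Lambda_{s,\sigma}$ do not depend on $t$, $\psi$ or $\psi'$. By \eqref{eq:pair} the contribution of this term is $\ip{\psi_t}{K_t\psi'_t}$, where
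\[
K_t(P)=-j!\int_0^t\rd\sigma\int_0^\infty\rd s\;\e^{isH(P)}\Lambda_{s,\sigma}(P)\e^{i\sigma H(P)}.
\]
Since $d/2>j+1$, we have
\begin{equation}\label{eq:conv}
\int_0^\infty\!\!\int_0^\infty\jap{s+\sigma}^{-d/2}\sigma^{j-1}\,\rd s\,\rd\sigma<\infty.
\end{equation}
So \eqref{eq:Lambda} shows that $K_t$ has a limit $K$ in $L^2_{\mathrm{loc}}(X;S_2(\cG))$. Finally
\[
|\ip{\psi_t}{(K_t-K)\psi'_t}|\le\|\psi\|\,\|K_t-K\|_{L^2(Q;S_2)}\sup_P\|\psi'(P)\|\to0,
\]
which proves \eqref{eq:key}.
\end{proof}

\begin{remark}
The condition $d\ge2n+3$ is dictated by \eqref{eq:conv}. Only the oldest boson supplies decay, while each of the other $j-1$ bosons costs one integration in time. For $j=1$ we recover the condition $d\ge5$ of \cite{Tao}.
\end{remark}

\subsection{Finite dimensionality}

\begin{theorem}\label{th:fin}
Let $E\in\R$ and $\varepsilon>0$. Set $X_0=\{P\mid\Sigma_{n+1}(P)\ge E+\varepsilon\}$ if $V=0$, and $X_0=X$ if $V\ne0$. Then for almost every $P\in X_0$ the space
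\[
\cK_E(P)=\cK(P)\cap\cG\cap1_{]-\infty,E]}(H(P))\cF
\]
is finite dimensional and is spanned by eigenvectors of $H(P)$.
\end{theorem}

\begin{proof}
There are finitely many detectors $M_\alpha$ of order $\le n$ such that \eqref{eq:det} holds for all $P\in X_0$ and $u\in\cK_E(P)$. If $V=0$ this is Proposition \ref{pr:det}. If $V\ne0$ we apply that proposition with an integer $n'$ so large that $\Sigma_{n'+1}\ge E+\varepsilon$ everywhere, and note that detectors of order $>n$ vanish on $\cG$.

Let $K$ be the sum of the functions associated to the $M_\alpha$ by Proposition \ref{pr:key}. Let $Q\subset X_0$ be a bounded Borel set on which $\|K(P)\|_2$ is bounded. Countably many such sets cover $X_0$ up to a null set. On $L^2(Q;\cG)$ both forms in \eqref{eq:key} are bounded uniformly in $t$, and the simple vectors are dense. So for $\psi\in\int_Q^\oplus\cK_E(P)\rd P$ we may take $\psi'=\psi$ in \eqref{eq:key}. This space is invariant under $\e^{-itH}$, hence
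\begin{equation}\label{eq:ineq}
\|\psi\|^2\le\sum_\alpha\|M_\alpha\psi_t\|^2=\mathrm{Re}\,\ip{\psi_t}{K\psi_t}+o(1).
\end{equation}
By the mean ergodic theorem in the Hilbert space $S_2(\cG)$, the limit
\[
\bar K(P)=\lim_{T\to\infty}\frac1T\int_0^T\e^{itH(P)}K(P)\e^{-itH(P)}\rd t
\]
exists and satisfies $\|\bar K(P)\|_2\le\|K(P)\|_2$. We average \eqref{eq:ineq} in time and use dominated convergence. This gives $\|\psi\|^2\le\mathrm{Re}\,\ip{\psi}{\bar K\psi}$.

An inequality between decomposable operators holds in almost every fiber. Thus, for almost every $P\in Q$, we have $\mathrm{Re}\,\ip{u}{\bar K(P)u}\ge1$ for all unit vectors $u\in\cK_E(P)$. If $u_1,\dots,u_r$ are orthonormal in $\cK_E(P)$, then
\[
r\le\sum_i|\ip{u_i}{\bar K(P)u_i}|^2\le\|K(P)\|_2^2.
\]
So $\cK_E(P)$ is finite dimensional. Since it reduces $H(P)$, it is spanned by eigenvectors.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

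By Proposition \ref{pr:fock}, $W^+$ is the restriction of a unitary operator $\cK\otimes\cF\to\cH$ which preserves energy and momentum. We denote this unitary operator also by $W^+$.

\begin{proof}[Proof of Theorem \ref{th:nelson}]
We apply Theorem \ref{th:fin} with all rational $E$ and $\varepsilon>0$. For almost every $P$ and each $E<\Sigma_{n+1}(P)$, the part of $\cK(P)$ of energy $\le E$ is then finite dimensional and spanned by eigenvectors. By Lemma \ref{lm:ac} the singular subspace of $H(P)$ is contained in $\cK(P)$. This proves (ii).

Let $\cK'$ be the part of $\cK$ on which $H<\Sigma_{n+1}(P)$. We have just seen that $\cK'\subset\Hb$. Since $\omega$ is subadditive, \eqref{eq:thr} gives
\[
\Sigma_{n+1}(q+k)\le\Sigma_{n+1}(q)+\omega(k).
\]
Therefore $H\ge\Sigma_{n+1}(P)$ on $W^+((\cK\ominus\cK')\otimes\cF)$. The spectral subspace in (i) is orthogonal to this space, so it is contained in $W^+(\cK'\otimes\cF)\subset W^+(\Hb\otimes\cF)$.
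\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nbody}]
We claim that the part of $\cK(P)$ with $N\le n$ and energy $\le E$ is finite dimensional, for almost every $P$ and all $E$. If $V\ne0$ this is Theorem \ref{th:fin}. If $V=v=0$ it is trivial, since then $A^+=A$ and $\cK(P)=\mathbb C\vac$. Together with Lemma \ref{lm:ac}, the claim proves (ii) and shows that $\cK\cap\cH^{(l)}=\Hb^{(l)}$ for $l\le n$. Since $W^+$ preserves the total number of bosons,
\[
\cH^{(n)}=\bigoplus_{r=0}^nW^+\big(\Hb^{(n-r)}\otimes L^2_{\mathrm{sym}}(X^r)\big).
\]
It remains to identify $W^+$ on each summand. Let $\psi\in\Hb^{(n-r)}\cap D(H)$ and $h\in\cD$. We project the relation
\[
W^+(\psi\otimes U(h)\vac)=\lim_{t\to+\infty}\e^{itH}U(h_t)\psi_t
\]
onto $\cH^{(n)}$ and write $U(h_t)$ in normal order. Since $\|a(h_t)\psi_t\|\to0$, we get
\[
W^+(\psi\otimes a^*(h)^r\vac)=\lim_{t\to+\infty}\e^{itH}a^*(h_t)^r\psi_t.
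\]
The vectors $\psi\otimes h^{\otimes r}$ are total. Hence $W^+_r$ exists and is equal to $\binom nr^{-1/2}W^+$ on the summand, which proves (i).
\end{proof}

\section{Appendix: the wave operator}

The following construction goes back to H{\o}egh-Krohn \cite{HK}; see also \cite{DeG}. We include the proof because we assume very little about $\Omega$.

\begin{proposition}\label{pr:fock}
The strong limits $U^+(h)$ exist for $h\in\cD$. The formula $W^+(\psi\otimes U(h)\vac)=U^+(h)\psi$ defines a unitary operator $\cK\otimes\cF\to\cH$. It transforms $H\otimes1+1\otimes\dG(\omega)$ into $H$ and $P\otimes1+1\otimes\dG(k)$ into $P$. If $v=0$ it also transforms $N\otimes1+1\otimes N$ into $N$.
\end{proposition}

\begin{proof}
Let $U_t(h)=\e^{itH}U(h_t)\e^{-itH}$. The operator $U(h)$ preserves $D(H)=D(H^0)$, and $U(h)^*a(g)U(h)=a(g)+i\ip{g}{h}$. Hence for $\psi\in D(H)$
\[
\frac{\rd}{\rd t}U_t(h)\psi=i\e^{itH}U(h_t)\big(-2\,\mathrm{Im}\ip{v_x}{h_t}+\phi(iV_xh_t)+\ip{h_t}{V_xh_t}\big)\psi_t.
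\]
This is integrable by \eqref{eq:apriori} and \eqref{eq:disp2}. So the strong limits $U^+(h)$ exist. They satisfy the Weyl relations and in particular are unitary.

Let $\psi,\psi'\in\cK\cap D(H)$ and $f_t(s)=\ip{\psi'}{U_t(sh)\psi}$. Then
\[
f_t'(s)=-s\|h\|^2f_t(s)+i\ip{a_t(h)\psi'}{U_t(sh)\psi}+i\ip{\psi'}{U_t(sh)a_t(h)\psi}.
\]
The last two terms tend to zero as $t\to+\infty$, uniformly in $s$. Thus $\ip{\psi'}{U^+(h)\psi}=\e^{-\|h\|^2/2}\ip{\psi'}{\psi}$. The vectors $U(h)\vac$ are total in $\cF$, so the Weyl relations show that $W^+$ is a well defined isometry. The intertwining properties follow from $\e^{-isH}U^+(h)=U^+(h_s)\e^{-isH}$ and from the analogous relations for $P$ and, if $v=0$, for $N$.

Let $\cR$ be the orthogonal complement of the range of $W^+$. It reduces $H$ and is stable under the $U^+(h)$. Suppose that $\cR\ne\{0\}$. Let $E$ be the bottom of the spectrum of $H$ in $\cR$, and choose a nonzero $\psi\in\cR$ of energy $\le E+m/2$. With $\phi_t(h)=\e^{itH}\phi(h_t)\e^{-itH}$, the estimate \eqref{eq:apriori} gives
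\[
\|(U_t(sh)-1-is\phi_t(h))\psi\|\le Cs^2
\]
uniformly in $t$. So the distance from $\phi_t(h)\psi$ to $\cR$ tends to zero. Since $2a(h)=\phi(h)+i\phi(ih)$, we get $a^+(h)\psi\in\cR$.

On the other hand, $A^+$ intertwines $H$ and $H_1$, and $\omega\ge m$. Hence $a^+(h)\psi$ has energy $\le E-m/2$, so it must vanish for all $h$. Then $\psi\in\cK$, which is contained in the range of $W^+$. This contradiction shows that $W^+$ is surjective.
\end{proof}

\end{document}
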